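\documentclass[10pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{Lemma}{Lemma}
\newtheorem{Theorem}{Theorem}
\newtheorem{Conjecture}{Conjecture}
\newtheorem{Definition}{Definition}
\newtheorem{Problem}{Problem}
\newtheorem{Corollary}{Corollary}
\newtheorem{Remark}{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\F}{\mathcal{F}}
\DeclareMathOperator{\vd}{vd}

\title{From thin lunes to Fejes T\'oth's conjecture on the areas of the cells generated by great circles
\footnote{2020 Mathematics Subject Classification: 52C30, 52A55, 52A40, 52C10.}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A family of $n$ great circles, no three of which have a common point, cuts the unit sphere into $n^2-n+2$ cells. In 1987 L. Fejes T\'oth conjectured that the ratio of the largest to the smallest cell area must tend to infinity with $n$. The best lower bound obtained so far for this ratio is the constant $13$. We prove the conjecture by showing that, for all large $n$, the ratio is at least $(\log n)^c$, where $c>0$ is an absolute constant. The same bound holds if up to $\exp(\sqrt[3]{\log n})$ of the circles are allowed to pass through a point. The proof examines the arrangement near a vertex of its thinnest lune. Its main tool is a regularity lemma for planar point sets in which every connecting line passes close to many further points.
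\end{abstract}

\section{Introduction}\label{sec:intro}

How evenly can a sphere be divided by $n$ great circles in general position? This question was studied by L. Fejes T\'oth \cite{FT} in 1987. He proved that, if $n$ is large, then some cell has more than $7.43$ times the area of another one, and he conjectured that $7.43$ can be replaced by any constant. The constant was recently raised to $13$ by Bhowmick \cite{Bh}. Both proofs add up isoperimetric inequalities over all cells. Ismailescu \cite{Is} obtained an unbounded ratio in a planar relative of the problem, where a disk is cut by lines that pairwise meet inside it, but his result does not imply the spherical conjecture. For more background we refer to \cite[Section 11.2]{BMP} and \cite{FFK}.

Bezdek and L\'angi \cite{BL} measure the evenness of such a tiling in two other ways: they maximize the smallest inradius, and they minimize the largest circumradius of the cells. In this paper we prove Fejes T\'oth's conjecture (Theorem~\ref{thm:main}), and we deduce that a large family in general position cannot be close to optimal in both problems of \cite{BL} (Corollary~\ref{cor:radii}). The proof goes through a statement on planar point sets (Theorem~\ref{thm:planar}).

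We write $\Sph^2$ for the unit sphere of the Euclidean space $\E^3$, and $\log$ for the natural logarithm. Let $\F$ be a family of $n\geq 3$ distinct great circles of $\Sph^2$. The closures of the components of $\Sph^2\setminus\bigcup\F$ are the {\it cells} of $\F$. The {\it multiplicity} $\kappa(\F)$ is the largest number of members of $\F$ through one point, and $\F$ is called {\it simple} if $\kappa(\F)=2$. The {\it area ratio} $\rho(\F)$ is the largest spherical area of a cell of $\F$ divided by the smallest one.

\subsection{Minimizing the area ratio of $n$ great circles in $\Sph^2$}

\begin{Problem}\label{prob:ratio}
For given $n\geq 3$ find the infimum $\rho_{\rm gc}(n,\Sph^2)$ of $\rho(\F)$ over all simple families $\F$ of $n$ great circles.
\end{Problem}

\begin{Conjecture}[L. Fejes T\'oth \cite{FT}]\label{conj:FT}
$\lim_{n\to\infty}\rho_{\rm gc}(n,\Sph^2)=\infty$.
\end{Conjecture}

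Our main result confirms this in a quantitative form, and for a wider class of families.

\begin{Theorem}\label{thm:main}
There are absolute constants $c>0$ and $n_0$ such that every family $\F$ of $n\geq n_0$ distinct great circles with $\kappa(\F)\leq\exp\left(\sqrt[3]{\log n}\right)$ satisfies
\[
\rho(\F)\geq(\log n)^c.
\]
In particular, $\rho_{\rm gc}(n,\Sph^2)\geq(\log n)^c$ for all $n\geq n_0$, and Conjecture~\ref{conj:FT} is true.
\end{Theorem}

The proof gives $c=10^{-6}$. We have not tried to optimize this value.

\begin{Remark}\label{rem:prism}
Some bound on the multiplicity is necessary. Indeed, $n-1$ equally spaced great circles through the poles, together with the equator, cut $\Sph^2$ into congruent triangles.
\end{Remark}

If every cell contains a cap of radius $r$ and is contained in a cap of radius $R$, then the area ratio is at most $\sin^2\frac R2/\sin^2\frac r2\leq (R/r)^2$. Hence, Theorem~\ref{thm:main} yields

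\begin{Corollary}\label{cor:radii}
Under the conditions of Theorem~\ref{thm:main}, the largest circumradius of the cells of $\F$ is at least $(\log n)^{c/2}$ times their smallest inradius.
\end{Corollary}

The triangles in Remark~\ref{rem:prism} have inradius of order $\frac1n$ (see \cite{BL}). On the other hand, three equally spaced pencils about the coordinate axes, with about $\frac n3$ circles each, generate cells of circumradius $O(\frac1n)$. By Corollary~\ref{cor:radii}, simple families cannot attain these two orders of magnitude simultaneously.

\begin{Remark}
A stronger conjecture, stated in \cite[Section 11.2, Conjecture 7]{BMP}, says that the smallest cell of a simple family has area $o(n^{-2})$. We do not prove this, as our argument also uses an upper bound on the areas of the cells.
\end{Remark}

\subsection{On planar sets with many points near every connecting line}

For points $p=(x_p,y_p)$ and $q=(x_q,y_q)$ of $\E^2$ we set $d(p,q):=|x_p-x_q|$. We identify a non-vertical line $\ell$ with the affine function whose graph it is, and we call $\vd(p,\ell):=|y_p-\ell(x_p)|$ the {\it vertical distance} of $p$ from $\ell$. If $d(p,q)>0$, then $\ell_{pq}$ denotes the line through $p$ and $q$, and $s(p,q)$ denotes its slope. For $P\subset\E^2$ and $H>0$ let $P(H):=P\cap[-H,H]^2$.

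\begin{Definition}\label{defn:admissible}
Let $\lambda\geq 1000$ and $\kappa\geq 2$ be integers, and let $Z\geq\lambda$. A finite set $P\subset\E^2$ is called {\rm $(\lambda,\kappa,Z)$-admissible} if it has the following properties.
\begin{itemize}
\item[(P1)] $P$ contains $(0,0)$ and $(2,0)$, and $d(p,q)\geq 1$ for any two distinct $p,q\in P$.
\item[(P2)] If $p,q\in P(Z)$ are distinct, $v=d(p,q)$, and $1\leq N\leq Z$ is an integer, then at least $N$ points $r\in P$ satisfy
\[
d(p,r)\leq\lambda Nv\qquad\text{and}\qquad\vd(r,\ell_{pq})\leq\lambda N^{3/2}v^{1/2}.
\]
\item[(P3)] If $p,q\in P$ are distinct, $v=d(p,q)$, and $T>0$, then at most $\kappa+4vT^2$ points $r\in P$ satisfy
\[
d(p,r)\geq 2v\qquad\text{and}\qquad|s(p,r)-s(p,q)|\leq T.
\]
\end{itemize}
\end{Definition}

\begin{Theorem}\label{thm:planar}
If there is a $(\lambda,\kappa,Z)$-admissible set, then $\sqrt{\log Z}\leq 5\left(\lambda^{10^5}+\log\kappa\right)$.
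\end{Theorem}

The two theorems are linked as follows. Near a vertex of a thin lune only few circles can cross the lune, because no cell is small. This gives (P3) for the suitably rescaled poles of the circles. Since no cell is large either, many circles have to run alongside the lune there, and this gives (P2). We show that (P1) and (P2) force the points with a close neighbor to behave like points of a curve whose slope is H\"older continuous with exponent $\frac12$. By (P3), the tangents of this curve keep away from its other points. Without sizeable gaps the curve would therefore be convex or concave on a large scale, and its slope would change too fast. So there are gaps at all scales, which leaves too few points for (P2).

The idea of examining a sparsely occupied strip along the line of two close points comes from the work of Schmidt \cite{Sch} and Roth \cite{Ro} on Heilbronn's triangle problem; see also Beck \cite{Be90} and Cohen, Pohoata and Zakharov \cite{CPZ}. Lemma~\ref{lem:regular} may be viewed as a metric relative of Beck's theorem \cite{Be83} that a planar set with few connecting lines has many collinear points. None of these results is needed in our proofs.

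In Section~\ref{sec:sphere} we derive Theorem~\ref{thm:main} from Theorem~\ref{thm:planar}. Section~\ref{sec:regular} contains the regularity lemma, and Section~\ref{sec:planar} the proof of Theorem~\ref{thm:planar}.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:sphere}

Throughout this section $n$ is larger than a suitable absolute constant. We write $\rho=\rho(\F)$ and $\kappa=\kappa(\F)$, and we assume that $\rho<(\log n)^{c}$ with $c=10^{-6}$. Set
\[
\lambda:=\lceil 1000\rho\rceil\qquad\text{and}\qquad Z:=n^{1/15}.
\]
Then $1000\leq\lambda\leq Z$, and $\lambda^{10^5}+\log\kappa=O\left(\sqrt[3]{\log n}\right)$. Thus, in order to contradict Theorem~\ref{thm:planar} it is enough to construct a $(\lambda,\kappa,Z)$-admissible set.

\subsection{The construction and property (P1)}

Let $\alpha$ be the smallest area of a cell, and let $u$ be the smallest angle between two members of $\F$, attained by $G_1$ and $G_2$. The caps of radius $\frac u2$ about the poles of the circles do not overlap, so $u=O(n^{-1/2})$. Consider a lune of angle $u$ bounded by $G_1$ and $G_2$. Its area is $2u$. Each of the at least $n-\kappa\geq\frac n2$ circles avoiding its vertices passes through its interior. Hence, the lune contains at least $\frac n2$ cells, and $\alpha\leq\frac{4u}{n}$. We put
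\[
\theta:=\tfrac12\tan u,\qquad\tau:=\sqrt{\alpha/\theta}\leq\sqrt{8/n}.
\]

Choose Cartesian coordinates $(X_1,X_2,X_3)$ such that $G_1$ and $G_2$ lie in the planes $X_2=0$ and $X_2=2\theta X_1$, respectively. We identify the open hemisphere $X_3>0$ with the $(t,z)$-plane by assigning to $(t,z)$ the unit vector in the direction of $(\tau t,\tau\theta z,1)$. Then the members of $\F$, apart from a possible one in the plane $X_3=0$, become lines, which we call the {\it lines of $\F$}. The spherical area element becomes
\[
\alpha\left(1+\tau^2t^2+\tau^2\theta^2z^2\right)^{-3/2}dt\,dz.
\]
It is at most $\alpha\,dt\,dz$ everywhere, and it is at least $\frac\alpha2\,dt\,dz$ in the square $[-Z^5,Z^5]^2$, since $Z^5=n^{1/3}$. This implies the following statements on Euclidean areas in the $(t,z)$-plane.
\begin{itemize}
\item[(a)] A bounded polygon whose sides lie on lines of $\F$ has area at least $1$.
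\item[(b)] The intersection of a cell with $[-Z^5,Z^5]^2$ has area at most $2\rho$.
\end{itemize}

To a point $p\in\E^2$ we assign the line $L_p$ with equation $z=L_p(t):=x_pt-y_p$. If $d(p,q)>0$, then $L_p$ and $L_q$ meet at $t=s(p,q)$, and for every $r\in\E^2$
\begin{equation}\label{eq:duality}
\vd(r,\ell_{pq})=|L_r(s(p,q))-L_p(s(p,q))|.
\end{equation}
Let $P$ be the set of those $p\in[-Z^5,Z^5]^2$ for which $L_p$ is a line of $\F$.

The circles $G_1$ and $G_2$ give the points $(0,0)$ and $(2,0)$. The plane of the circle belonging to $p$ has the normal vector $(\theta x_p,-1,-\tau\theta y_p)$. Radial projection from the plane $X_2=-1$ to $\Sph^2$ does not increase distances. Hence, for distinct $p,q\in P$ we have $u\leq\theta\, d(p,q)+\tau\theta|y_p-y_q|$, and so
\[
d(p,q)\geq\frac{2u}{\tan u}-2\tau n^{1/3}\geq 1.
\]
This proves (P1).

\subsection{Property (P3)}

Fix distinct points $p,q\in P$, and let $v=d(p,q)$ and $s=s(p,q)$. We call a line of $\F$ {\it steep} if it is parallel to the $z$-axis, or if its slope differs from $x_p$ by at least $2v$.

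\begin{Lemma}\label{lem:wedge}
For every $T>0$, at most $4vT^2$ steep lines meet $L_p$ at a point with $0<|t-s|\leq T$.
\end{Lemma}

\begin{proof}
Let a steep line meet $L_p$ at $t=s+\sigma$, where $0<\sigma\leq T$. If it is parallel to the $z$-axis, then it meets $L_q$ at the same value of $t$. If its slope is $x_p+\xi$, then it meets $L_q$ at
\[
t=s+\frac{\xi}{\xi-(x_q-x_p)}\,\sigma\in(s,s+2T].
\]
In both cases it intersects the angular domain lying between $L_p$ and $L_q$ in the half plane $t\geq s$ in a chord on which $t\leq s+2T$. If there are $i$ such lines, then their chords cut the domain into at least $i+1$ pieces. The part of the domain with $t>s+2T$ belongs to a single piece. The other pieces lie in a triangle of area $2vT^2$, and thus $i\leq 2vT^2$ by (a). The lines with $-T\leq\sigma<0$ are counted in the same way.
\end{proof}

If $r$ is as in (P3), then $L_r$ is steep. It either passes through the common point of $L_p$ and $L_q$, or it is counted in Lemma~\ref{lem:wedge}. This proves (P3).

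\subsection{Property (P2)}

Assume in addition that $p,q\in P(Z)$, so that $1\leq v\leq 2Z$ and $|s|\leq 2Z$. For an integer $1\leq N\leq Z$ let
\[
T:=\sqrt{N/v},\qquad\eta:=\frac{108\rho N^2}{T}=108\rho N^{3/2}v^{1/2},
\]
and consider the parallelogram
\[
\Pi:=\left\{(t,z)\ \Big|\ \tfrac T3\leq t-s\leq\tfrac{2T}{3},\ |z-L_p(t)|\leq\eta\right\}.
\]
It lies in $[-Z^5,Z^5]^2$ and has area $72\rho N^2$. By (b), the lines of $\F$ cut it into at least $36N^2$ pieces. As $i$ lines produce at most $(i+1)^2$ pieces, at least $6N-1\geq 5N$ lines of $\F$ meet $\Pi$. By Lemma~\ref{lem:wedge}, at most $4N$ of them are steep lines meeting $L_p$ at a point with $s<t\leq s+T$. We discard these.

Take one of the at least $N$ remaining lines. It is not parallel to the $z$-axis, so it is $L_r$ for some $r\in\E^2$. We have
\[
d(p,r)\leq\frac{3\eta}{T}=324\rho Nv\leq\lambda Nv.
\]
Indeed, otherwise $L_r$ would be steep, and starting from $\Pi$ it would reach $L_p$ before $t$ changes by $\frac T3$. Now (\ref{eq:duality}) gives
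\[
\vd(r,\ell_{pq})\leq\eta+\frac{3\eta}{T}\cdot\frac{2T}{3}=3\eta\leq\lambda N^{3/2}v^{1/2}.
\]
These estimates also show that the coordinates of $r$ are $O(Z^4)$, and hence $r\in P$. This proves (P2), and completes the derivation of Theorem~\ref{thm:main} from Theorem~\ref{thm:planar}.

\section{H\"older continuity of the slopes in an admissible set}\label{sec:regular}

From now on $P$ is a $(\lambda,\kappa,Z)$-admissible set. In this section only (P1) and (P2) are used. For distinct $p,p'\in P$ and $k>0$ let
\[
B(p,p',k):=\left\{r\in P\ |\ d(p,r)\leq k,\ \vd(r,\ell_{pp'})\leq k^{3/2}\right\}.
\]

\begin{Lemma}\label{lem:block}
If $p,p'\in P(Z)$, $0<d(p,p')\leq U$ and $\lambda U\leq k\leq Z$, then $|B(p,p',k)|\geq\frac{k}{2\lambda U}$.
\end{Lemma}

\begin{proof}
Apply (P2) with $v=d(p,p')$ and $N=\lfloor\frac{k}{\lambda U}\rfloor\geq\frac{k}{2\lambda U}$. We have $\lambda Nv\leq k$, and therefore $\lambda N^{3/2}v^{1/2}\leq(\lambda Nv)^{3/2}\leq k^{3/2}$.
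\end{proof}

\begin{Definition}
A point $p\in P(H)$ is called {\rm $(U,H)$-paired} if there is some $p'\in P(H)$ with $0<d(p,p')\leq U$. Any such $p'$ is a {\rm partner} of $p$.
\end{Definition}

\begin{Remark}\label{rem:unpaired}
The abscissae of the points of $P(H)$ that are not $(U,H)$-paired differ pairwise by more than $U$. Hence, an interval of length $k\geq U$ contains at most $\frac{2k}{U}$ of them.
\end{Remark}

The next lemma is the heart of the proof. For an integer $j\geq 0$ we set $H_j:=2^{-j(j+1)}Z$. These numbers serve only to keep the induction inside the range where (P2) is available.

\begin{Lemma}\label{lem:regular}
Let $j\geq 0$ and $U\geq\lambda^{60}$ be integers, and assume that $H_j\geq 1$. Let $p$ and $q$ be distinct $(U,H_j)$-paired points with $U^8d(p,q)\leq 2^j$, and let $p'$ be a partner of $p$. Then
\[
|s(p,q)-s(p,p')|\leq U^{40}\sqrt{d(p,q)}.
\]
\end{Lemma}

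\begin{proof}
We use induction on $j$, for all $U$ simultaneously. For $j=0$ there is nothing to prove. Let $j\geq 1$, assume the statement for $j-1$, and suppose that it fails for $j,U,p,q,p'$. Let $q'$ be a partner of $q$. We introduce the notation
\begin{gather*}
D:=d(p,q),\qquad V:=\lambda^3U,\qquad M:=20\lambda V,\qquad k:=U^4D,\qquad K:=10\lambda Mk=200\lambda^5Uk,\\
h:=U^2\sqrt k,\qquad w:=U^4k^{3/2},\qquad S:=U^{30}\sqrt k,\qquad J:=\vd(q,\ell_{pp'}).
\end{gather*}
The numerical estimates below all follow from $D\geq1$, $\lambda\geq 1000$ and $U\geq\lambda^{60}$. Our indirect assumption means that
\begin{equation}\label{eq:J}
J>U^{40}D^{3/2}=U^{34}k^{3/2}=U^4Sk.
\end{equation}
Note also that $K\leq U^6D\leq 2^j\leq Z$ and $H_{j-1}=4^jH_j\leq Z$.

We call a point $r\in P(H_{j-1})$ with $d(p,r)\leq K$ {\it good} if it is $(V,H_{j-1})$-paired, and {\it bad} otherwise. By Remark~\ref{rem:unpaired},
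\begin{equation}\label{eq:bad}
\text{the number of bad points is at most }\frac{4K}{V}=800\lambda^2k.
\end{equation}
The points $p$ and $q$ are good. For every other good point $r$ we also fix a partner $r'$. For all good $r$ we write $\ell_r:=\ell_{rr'}$ and $t_r:=s(r,r')$.

\medskip
\emph{Step 1: there is a set $\mathcal R$ of fewer than $M$ good points such that for every good $r$ some $g\in\mathcal R$ satisfies $|t_r-t_g|\leq S$ and $\vd(r,\ell_g)\leq w$.}

For a good point $r$ let $B_r:=B(r,r',K)$. By Lemma~\ref{lem:block}, $|B_r|\geq\frac{K}{2\lambda V}=\frac{10K}{M}$. By (P1), the union of all these sets has at most $4K+1$ elements. Let $\mathcal R$ be a maximal set of good points such that $|B_g\cap B_{\bar g}|\leq\frac{K}{M^2}$ for any two distinct $g,\bar g\in\mathcal R$. The sets belonging to $M$ elements of $\mathcal R$ would cover at least $10K-\binom M2\frac{K}{M^2}>9K$ points. Thus, $|\mathcal R|<M$.

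Let $r$ be good. By maximality, $|B_r\cap B_g|>\frac{K}{M^2}\geq 2$ for some $g\in\mathcal R$, possibly $g=r$. So $B_r\cap B_g$ contains two points whose abscissae differ by at least $\frac{K}{2M^2}$. Both abscissae are within $K$ of $x_r$, and at both of them $|\ell_r-\ell_g|\leq 2K^{3/2}$. It follows that
\[
|t_r-t_g|\leq 8M^2\sqrt K\leq S,\qquad\vd(r,\ell_g)\leq 10M^2K^{3/2}\leq\lambda^{19}U^{7/2}k^{3/2}\leq w.
\]

\medskip
\emph{Step 2: let $\ell$ be a line whose slope $s$ satisfies $|s-t_r|\geq\frac S2$ for all good $r$, and let $g$ be a good point. Then at most one good point $r$ satisfies both $\vd(r,\ell)\leq 2h$ and $\vd(r,\ell_g)\leq w$.}

Suppose that $r_1$ and $r_2$ are two such points. At their abscissae $|\ell-\ell_g|\leq 2h+w\leq 2w$, and hence
\[
d(r_1,r_2)\leq\frac{8w}{S}=8U^{-26}k=8U^{-22}D.
\]
Consequently, $V^8d(r_1,r_2)\leq\frac12U^8D\leq 2^{j-1}$, and the inductive assumption applies with $V$ in place of $U$. Since $V^{40}=\lambda^{120}U^{40}\leq U^{42}$, it gives
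\[
|s(r_1,r_2)-t_{r_1}|\leq V^{40}\sqrt{d(r_1,r_2)}\leq 3U^{29}\sqrt k.
\]
On the other hand, $d(r_1,r_2)\geq 1$ implies $|s(r_1,r_2)-s|\leq 4h$. Therefore $|s-t_{r_1}|\leq(3U^{29}+4U^2)\sqrt k<\frac S2$, contrary to the choice of $\ell$.

\medskip
We say that a pair $(a,b)$ of distinct points of $P$ is {\it transversal} if $|s(a,b)-t_r|\geq S$ for all good $r$. Let $m:=\lceil\frac{k}{4\lambda U}\rceil$.

\medskip
\emph{Step 3: there are disjoint sets $A\subseteq B(p,p',k)$ and $B\subseteq B(q,q',k)$, each consisting of $m$ good points of $P(2^jH_j)$, such that at least half of the pairs in $A\times B$ are transversal.}

We have $|t_p|,|t_q|\leq 2H_j$ and $\sqrt k\leq U^2D\leq 2U^2H_j$. So the coordinates of the points of $B(p,p',k)$ and $B(q,q',k)$ have absolute value at most
\[
H_j+2kH_j+k^{3/2}\leq 5U^6DH_j\leq 2^jH_j.
\]
Their abscissae are within $2k\leq K$ of both $x_p$ and $x_q$. In particular, each of these points is good or bad. By Lemma~\ref{lem:block}, each of the two sets has at least $\frac{k}{2\lambda U}$ elements, and by Remark~\ref{rem:unpaired}, at most $\frac{4k}{V}$ of them are bad.

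The affine function $f:=\ell_p-\ell_q$ satisfies $|f(x_q)|=J$. If $|f(x_a)|\leq\frac JV$ for some $a\in B(p,p',k)$, then the slope of $f$ has absolute value at least $\frac{J}{4k}$. Hence, there are at most $\frac{8k}{V}+1\leq\frac{9k}{V}$ such points $a$. As $\frac{k}{2\lambda U}-\frac{13k}{V}\geq\frac{k}{4\lambda U}$, we can choose sets $A\subseteq B(p,p',k)$ and $B\subseteq B(q,q',k)$ of $m$ good points each, with $|f(x_a)|>\frac JV$ for all $a\in A$.

Let $e_r:=y_r-\ell_q(x_r)$ for $r\in A\cup B$. For $a\in A$ and $b\in B$ we have $d(a,b)\leq 3k$ and, by (\ref{eq:J}),
\[
|e_b|\leq k^{3/2},\qquad|e_b-e_a|\geq\frac JV-2k^{3/2}\geq\frac{J}{2V}.
\]
In particular, $A$ and $B$ are disjoint. Now fix $a\in A$, and put $\sigma_b:=s(a,b)-t_q$ for $b\in B$. Then $\sigma_b(x_b-x_a)=e_b-e_a$, and so $|\sigma_b|\geq\frac{J}{6Vk}$. If $b,\bar b\in B$ satisfy $|\sigma_b-\sigma_{\bar b}|\leq 4S$, then
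\[
|\sigma_b(x_b-x_{\bar b})|=|e_b-e_{\bar b}+(\sigma_{\bar b}-\sigma_b)(x_{\bar b}-x_a)|\leq 2k^{3/2}+12Sk\leq 14Sk,
\]
and by (\ref{eq:J}),
\begin{equation}\label{eq:close}
d(b,\bar b)\leq\frac{84VSk^2}{J}\leq\frac{84\lambda^3k}{U^3}.
\end{equation}
If $(a,b)$ is not transversal, then by Step 1 we have $|s(a,b)-t_g|\leq 2S$ for some $g\in\mathcal R$. Any two points $b$ belonging to the same $g$ satisfy (\ref{eq:close}). Thus, the number of $b\in B$ for which $(a,b)$ is not transversal is at most
\[
M\left(1+\frac{84\lambda^3k}{U^3}\right)\leq\frac{1700\lambda^7k}{U^2}\leq\frac m2.
\]

\medskip
\emph{Step 4: a double count.}

Let $\mathcal T$ be the set of triples $(a,b,r)$ such that $(a,b)\in A\times B$ is transversal, $r$ is bad, and $\vd(r,\ell_{ab})\leq h$.

Take a transversal pair $(a,b)\in A\times B$, and apply (P2) to it with $N=2M\leq Z$. We obtain $2M$ points $r\in P$ with
\[
d(a,r)\leq 6\lambda Mk,\qquad\vd(r,\ell_{ab})\leq\lambda(2M)^{3/2}\sqrt{3k}\leq h.
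\]
They satisfy $d(p,r)\leq k+6\lambda Mk\leq K$. Since $a,b\in P(2^jH_j)$, their coordinates have absolute value at most
\[
2^jH_j(1+2K+h)\leq 2^jH_j\cdot 4U^6D\leq H_{j-1}.
\]
So each of them is good or bad. By Steps 1 and 2, at most $|\mathcal R|<M$ of them are good. Therefore
\begin{equation}\label{eq:lower}
|\mathcal T|\geq\frac{m^2M}{2}.
\end{equation}

Next, let $(a,b,r)\in\mathcal T$. At least one of $d(a,r)$ and $d(b,r)$ is not less than $\frac12d(a,b)$. Assume that this is so for $d(a,r)$. The lines $\ell_{ar}$ and $\ell_{ab}$ agree at $x_a$ and differ by at most $h$ at $x_r$. Hence, their slopes differ by at most $h\leq\frac S2$, and $\vd(b,\ell_{ar})\leq 2h$. Moreover, $b$ is good and $\vd(b,\ell_q)\leq k^{3/2}\leq w$. So Step 2, applied with $\ell=\ell_{ar}$ and $g=q$, shows that among the triples of this kind $b$ is determined by $a$ and $r$. In the same way, using $g=p$, we see that among the triples with $d(b,r)\geq\frac12d(a,b)$ the point $a$ is determined by $b$ and $r$. Thus, every bad point occurs in at most $2m$ triples, and (\ref{eq:bad}) gives
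\begin{equation}\label{eq:upper}
|\mathcal T|\leq 1600\lambda^2km.
\end{equation}

From (\ref{eq:lower}) and (\ref{eq:upper}) we get $mM\leq 3200\lambda^2k$. However, $mM\geq\frac{k}{4\lambda U}\cdot 20\lambda^4U=5\lambda^3k\geq 5000\lambda^2k$. This contradiction proves Lemma~\ref{lem:regular}.
\end{proof}

\section{Proof of Theorem~\ref{thm:planar}}\label{sec:planar}

We fix the integers
\[
U:=\lambda^{60},\qquad\Lambda:=U^{40},\qquad Q:=3\Lambda^{24}=3\lambda^{57600},\qquad W:=\kappa\Lambda^4Q^{\lambda Q}.
\]
Since $\log W\leq\lambda^{10^5}+\log\kappa$, it is enough to show that $\log Z\leq 25(\log W)^2$. Suppose the contrary, and let $j:=\lceil 3\log_2W\rceil$. Then $j+1\leq 5\log W$, and therefore
\[
H_j\geq W^2\qquad\text{and}\qquad 2U^8W^2\leq W^3\leq 2^j.
\]
Let $\Gamma$ be the set of $(U,W^2)$-paired points. For each $p\in\Gamma$ we fix a partner $p'$, and we write $t_p:=s(p,p')$. By Lemma~\ref{lem:regular},
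\begin{equation}\label{eq:holder}
|s(p,q)-t_p|\leq\Lambda\sqrt{d(p,q)}\qquad\text{for any two distinct }p,q\in\Gamma.
\end{equation}
Property (P3) yields an inequality in the opposite direction.

\begin{Lemma}\label{lem:avoid}
If $p,q\in\Gamma$ and $d(p,q)\geq\kappa\Lambda^4$, then $|s(p,q)-t_p|\geq\Lambda^{-2}\sqrt{d(p,q)}$.
\end{Lemma}

\begin{proof}
Let $D:=d(p,q)$, $T:=\Lambda^{-2}\sqrt D$ and $k:=\frac{D}{4\Lambda^3}$. Note that $\lambda U\leq k\leq Z$. Suppose that $|s(p,q)-t_p|<T$, and let $r\in B(q,q',k)$. By (\ref{eq:holder}), with the roles of $p$ and $q$ interchanged,
\[
\vd(r,\ell_{pq})\leq k^{3/2}+\Lambda\sqrt D\,k\leq 2\Lambda\sqrt D\,k.
\]
Furthermore, $d(p,r)\geq\frac D2\geq 2U$. Hence $|s(p,r)-s(p,q)|\leq\frac{4\Lambda k}{\sqrt D}=T$, and so $|s(p,r)-t_p|\leq 2T$. Comparing Lemma~\ref{lem:block} with (P3) for the pair $p,p'$, we obtain
\[
\frac{D}{8\lambda U\Lambda^3}\leq|B(q,q',k)|\leq\kappa+16UT^2\leq\frac{17UD}{\Lambda^4}.
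\]
This means that $\Lambda\leq 136\lambda U^2$, which is false.
\end{proof}

The two inequalities together force $\Gamma$ to have gaps at every large scale.

\begin{Lemma}\label{lem:porous}
Among any $Q$ consecutive half-open intervals of equal length $\delta\geq\kappa\Lambda^4$ there is one that contains the abscissa of no point of $\Gamma$.
\end{Lemma}

\begin{proof}
Suppose not, and let $m:=\Lambda^{24}$. Choosing a point from every second interval, we find $p_0,p_1,\ldots,p_m\in\Gamma$ with increasing abscissae and $\delta\leq d(p_i,p_{i+1})\leq 3\delta$. We normalize the slopes by setting $t_i:=t_{p_i}/\sqrt\delta$ and, for $i<l$, $s_{i,l}:=s(p_i,p_l)/\sqrt\delta$. By (\ref{eq:holder}) and Lemma~\ref{lem:avoid},
\begin{equation}\label{eq:twosided}
\Lambda^{-2}\sqrt{l-i}\leq|s_{i,l}-t_i|\leq 2\Lambda\sqrt{l-i},\qquad|s_{i,l}-t_l|\leq 2\Lambda\sqrt{l-i}.
\end{equation}
In particular,
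\begin{equation}\label{eq:tangents}
|t_l-t_i|\leq 4\Lambda\sqrt{l-i}.
\end{equation}

First, we show that $F(i,l):=s_{i,l}-t_i$ has the same sign for all pairs with $l-i\geq\Lambda^8$. The number $s_{i,l+1}$ is a weighted mean of $s_{i,l}$ and $s_{l,l+1}$, in which the latter has weight at most $\frac{3}{l+1-i}$. By (\ref{eq:twosided}), $|s_{l,l+1}-s_{i,l}|\leq 4\Lambda\sqrt{l-i}$. Hence $|s_{i,l+1}-s_{i,l}|\leq 12\Lambda$, and similarly $|s_{i-1,l}-s_{i,l}|\leq 12\Lambda$. In view of (\ref{eq:tangents}), $F(i,l)$ changes by at most $16\Lambda$ if $l$ is increased by one or $i$ is decreased by one. On the other hand, $|F(i,l)|\geq\Lambda^2>16\Lambda$ whenever $l-i\geq\Lambda^8$. So in this range $F(i,l)$ has the sign of $F(0,m)$. Reflecting the points in the $x$-axis if necessary, we may assume that this sign is positive.

Let $l-i\geq\Lambda^8$. Then
\[
s_{i,i+1}\leq t_i+2\Lambda<t_i+\Lambda^2\leq s_{i,l}.
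\]
Since $s_{i,l}$ is a weighted mean of $s_{i,i+1}$ and $s_{i+1,l}$, it follows that $s_{i,l}<s_{i+1,l}$. If $l-i=\Lambda^{16}$, then repeated use of this inequality, together with (\ref{eq:twosided}), gives
\[
t_i+\Lambda^6\leq s_{i,l}\leq s_{l-\Lambda^8,\,l}\leq t_l+2\Lambda^5.
\]
Thus, $t_{i+\Lambda^{16}}-t_i\geq\frac12\Lambda^6$ for all $0\leq i\leq m-\Lambda^{16}$. Adding up $\Lambda^8$ of these inequalities, we get $t_m-t_0\geq\frac12\Lambda^{14}$. But (\ref{eq:tangents}) gives $t_m-t_0\leq 4\Lambda^{13}$, a contradiction.
\end{proof}

It remains to count the points of $\Gamma$ with abscissa in $[-W,W]$. By (P1), a half-open interval of length $\kappa\Lambda^4$ contains at most $\kappa\Lambda^4$ abscissae of points of $\Gamma$. By Lemma~\ref{lem:porous} and induction on $i$, a half-open interval of length $\kappa\Lambda^4Q^i$ contains at most $\kappa\Lambda^4(Q-1)^i$ of them. We take $i=\lambda Q$, and cover $[-W,W]$ by three half-open intervals of length $W$. Then the number in question is at most
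\[
3W\left(1-\frac1Q\right)^{\lambda Q}\leq 3We^{-\lambda}.
\]
On the other hand, the set $B((0,0),(2,0),W)$ lies in $P(W^2)$, and by Lemma~\ref{lem:block} it has at least $\frac{W}{4\lambda}$ elements. By Remark~\ref{rem:unpaired}, all but at most $\frac{4W}{U}$ of them belong to $\Gamma$. Therefore
\[
\frac{1}{4\lambda}-\frac{4}{\lambda^{60}}\leq 3e^{-\lambda},
\]
which is false for $\lambda\geq 1000$. This proves Theorem~\ref{thm:planar}, and with it Theorem~\ref{thm:main}.

\end{document}
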